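% Claude. Autonomous unpublished manuscript
\input amstex
\documentstyle{amsppt}
\magnification=\magstep1
\define\k{\kappa}
\define\a{\alpha}
\define\eps{\varepsilon}
\define\res{\restriction}
\define\cat{{}^\frown}
\define\lh{\operatorname{lh}}
\define\hgt{\operatorname{ht}}
\topmatter
\title
Weak diamond can fail at a weakly compact cardinal
\endtitle
\subjclass 03E05, 03E35, 03E55 \endsubjclass
\keywords Weak diamond, stationary sets, weakly compact cardinals,
measures, Prikry type forcing \endkeywords
\abstract
The weak diamond $\Phi_\k$ of Devlin and Shelah holds at every
measurable cardinal and, under GCH, at every successor cardinal.
Whether it holds at every weakly compact cardinal has been an open
problem. From a supercompact cardinal $\k$ we construct a generic
extension in which $\Phi_\k$ fails and $\k$ is weakly compact, in fact
strongly unfoldable. We also show that $\Phi_\k$ can fail at a weakly
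compact cardinal in a model of GCH.
\endabstract
\endtopmatter

\document

We say that a coloring $F:2^{<\k}\to 2$ {\it codes} $g:\k\to2$ if there
is $z\in2^\k$ such that $F(z\res\a)=g(\a)$ for a club of $\a<\k$. The
weak diamond $\Phi_\k$ states that no coloring codes every $g$. It
follows from $\diamondsuit_\k$, so it holds at subtle cardinals
(cf.[JK69]). For $\k=\lambda^+$ it follows from $2^\lambda<2^\k$
(cf.[DS78]).

H.Woodin used Radin forcing to destroy $\diamondsuit_\k$ at a Mahlo
cardinal. O.Ben-Neria, S.Garti and Y.Hayut destroyed $\Phi_\k$ at an
inaccessible in the same way (cf.[BGH19]). Here $\k$ can be the least
inaccessible (cf.[Go16]) or satisfy simultaneous stationary reflection
(cf.[BN19]). These constructions violate GCH below $\k$. They also
cannot reach weak compactness, since a weakly compact $\k$ satisfies
$\diamondsuit_\k$ in every Radin extension (cf.[BZ21], and [BZ22] for
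further obstacles). The weakly compact case is left open in [BGH19].
Question 1.12 of [GaS20] asks it even for the weak diamond restricted to
regular cardinals. The ordinary diamond restricted to regular cardinals
is known to be able to fail at strongly unfoldable cardinals
(cf.[Ha92], [DH06]). We answer both questions:

\proclaim{Theorem}
Assume that $\k$ is supercompact.
\roster
\item There is a generic extension in which $\k$ is strongly unfoldable,
hence totally indescribable and weakly compact, and $\Phi_\k$ fails.
\item If GCH holds, there is a generic extension in which GCH holds,
$\k$ is weakly compact, and $\Phi_\k$ fails.
\endroster
\endproclaim

The forcing adds functions $x_i:\k\to\k$, arranged in $\k^+$ layers,
whose segments are drawn from $\k$-complete ultrafilters. A function $g$
will be coded with the help of an $x_i$ from a layer above its name. We
use only $\chi$ ultrafilters, and each $x_i$ has $2^\chi$ versions, so
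one version can record the behaviour of $g$ at all of them. This idea
comes from Woodin's proof and from [BGH19]. The value $g(\a)$ is decided
only after stage $\a$, so each ultrafilter carries promises about what
follows it. Finally, we replace the linear measure sequence of Radin
forcing by a family that is invariant under permutations of the layers.
Rearranging coordinates, as in [Ha92], then gives indescribability.

\demo{Proof}
We prove both parts together. A complete Boolean algebra $\Bbb B$ is
{\it $\a$-Prikry} if there are a poset $P$ and a monotone map
$p\mapsto|p|$ onto a dense subset of $\Bbb B^+$ with two properties:
descending sequences of length $<\a$ in $P$ have lower bounds, and for
all $p\in P$, $c\in\Bbb B$ there is $p'\le p$ with $|p'|\le c$ or
$|p'|\le-c$. So $\Bbb B$ is a Prikry type forcing whose direct extension
is the order of $P$. In case (1) every $\k$-Prikry algebra is called
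{\it admissible}, and in case (2) only those that force GCH. An
{\it $\a$-triple} is $(c,\vec y,y)$ with $c\subseteq\a$,
$\vec y\in(\a^\a)^\a$ and $y\in\a^\a$.

\proclaim{Lemma 1}
The ground model $V^0$ has a generic extension $V$, satisfying GCH in
case {\rm(2)}, with a two-valued function $F$ on the $\a$-triples,
$\a<\k$, such that the following holds. Let $\Bbb B$ be admissible, let
$\dot H$ name a set of $\k$-triples, and let $\theta=|V_\theta|>\k$ with
$\Bbb B\in V_\theta$. Then every $\Bbb B$-generic extension $V[G]$
contains a $V$-ultrafilter with a well-founded ultrapower $j:V\to N$
such that $\k$ is the critical point, $j(\k)>\theta$,
$j\res V_\theta\in N$, $V_\theta^N=V_\theta^{V[G]}$, and a $\k$-triple
$z$ is in $H$ iff $j(F)(z)=1$.
\endproclaim

\demo{Proof}
Let $\ell$ be a Laver function (cf.[La78]). As in [GS89] we use Gitik's
Easton support iteration $P_\k$ of Prikry type forcings. Suppose that
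$\a$ is inaccessible and $\ell''\a\subseteq V_\a$. Suppose also that
$\ell(\a)$ consists of a $P_\a$-name for an algebra admissible at $\a$
with its poset $P$, a name $\dot H_\a$ for a set of $\a$-triples in the
further extension, and an ordinal. Then we force with this algebra at
stage $\a$, and $F$ on $\a$-triples is the characteristic function of
$H_\a$. Elsewhere $F=0$. In case (2) we also force with $Add(\a^+,1)$ at
the singular limits $\a$ of such stages.

We use the following properties of the iteration (cf.[Gi10, Section
6.3]). It has size $\k$, is $\k$-c.c., and is a direct limit. Its tails
have the Prikry property, and direct extension in a tail whose first
nontrivial stage is $\beta$ is $\beta$-closed. Hence such a tail adds no
bounded subset of $\beta$. In case (2), GCH follows by induction. At a
limit $\a$ of nontrivial stages $|P_\a|\le\a$ if $\a$ is inaccessible,
and $|P_\a|\le\a^+$ otherwise. So GCH can fail only at a singular $\a$,
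with $2^\a=\a^{++}$, and $Add(\a^+,1)$ restores it.

Given names for $\Bbb B$, $P$ and $\dot H$, take a much larger
$\lambda>\theta$ and a $\lambda$-supercompact $j_0:V^0\to M$ such that
$j_0(\ell)(\k)$ consists of these names and $\lambda$. Forcing with the
tail over $V[G]$ lifts $j_0$ to
$j_1:V\to N_1=M[G_\k][G][G_{\text{tail}}]$. The ultrafilter derived from
$j_1''V_\theta$ is in $N_1$. The tail adds no subsets of $\lambda$, so it
is in $V[G]$. The range of the factor map $N\to N_1$ contains $\theta$,
$G$ and every element of $V_\theta$. So this map is the identity on
$V_\theta^{V[G]}$, and $j$ inherits the required properties from $j_1$.
\qed
\enddemo

We work in $V$. The trivial algebra shows that $\k$ is still
supercompact, so $\k$-complete filters extend to $\k$-complete
ultrafilters. Put
$$\mu=|V_{\k^++\omega+1}|,\qquad \chi=2^\mu,\qquad\Theta=2^\chi .$$
Each $\eta<\Theta$ codes a sequence $\langle\eta(\nu):\nu<\chi\rangle$
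from $\Theta$, and every such sequence has a code. By [EK65], if
$|S|\le\Theta$ and $|S'|\le\chi$ there is a {\it dense family}: a set of
at most $\chi$ functions $S\to S'$ which contains an extension of every
partial function of size $\le\k$.

Let $V_\Upsilon$ be sufficiently elementary in $V$. Fix
$X\prec V_\Upsilon$ of size $\chi$, closed under $\mu$-sequences, with
$\k,F\in X$ and $\chi\subseteq X$. Members of $X$ of size $\le\chi$ are
subsets of $X$. In particular $V_{\k^++\omega}\subseteq X$.

Let $I=\k^+\times\k^+$, and call the first coordinate of $i\in I$ its
{\it height} $\hgt(i)$. Put $I_h=\{i:\hgt(i)<h\}$, and let $\Gamma$ be
the group of height-preserving permutations of $I$. Put
$I'=I\times\Theta$, where $(i,\eta)$ has the height of $i$. We shall
choose ordinals $\eta_h<\Theta$ by recursion on $h<\k^+$ and put
$$e(i)=(i,\eta_{\hgt(i)}).$$

The letter $b$ denotes subsets of $I$, and $a,a'$ denote subsets of size
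$\le\k$. Write $a\prec b$ if $a\subseteq b$ and some $i\in b$ is higher
than all elements of $a$. Then $\rho(a)<\rho(b)$, where
$\rho(b)=\sup\{\hgt(i)+1:i\in b\}$.

A {\it stem} is a sequence $t=\langle t_i:i\in I\rangle$ from
$\k^{<\k}$. It is {\it small} if fewer than $\k$ of the $t_i$ are
nonempty. Stems are concatenated coordinatewise. We write $s=_a^*t$ if
$s$ and $t$ differ at fewer than $\k$ coordinates in $a$.

By recursion on $\rho(a)$, an {\it $a$-set} is a set of pairs
$(t\res a,o)$, where $o$ is a set of $a'$-promises for various
$a'\prec a$. An {\it $a$-promise} is a triple $(a,t\res a,Z)$ with $Z$
an $a$-set, and we write it as $(a,t,Z)$. An {\it obligation} is any set
$o$ of promises, and $o|b$ consists of its $a$-promises with
$a\prec b$. We say that $(t,o)$ lies in $Z$ if $(t\res a,o|a)\in Z$. In
this way an $a$-set is also an $a'$-set for $a'\supseteq a$. All these
objects are in $V_{\k^++\omega}$.

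An {\it array} is a sequence $\langle y_\xi:\xi\in I'\rangle$ from
$\k^{<\k}$ such that the length of $y_{(i,\eta)}$ depends only on $i$
and is $0$ for all but fewer than $\k$ of the $i$. A {\it plan} is
$L=(J,U,f,o)\in X$, where $|J|\le\chi$, $U$ is a $\k$-complete (possibly
principal) ultrafilter on $J$, each $f(k)$ is an array, each $o(k)$ is an
obligation, and:
\roster
\item"(P)" for all $\xi\ne\xi'$ and $\delta<\k$, for almost all $k$, the
sequences $f(k)_\xi$ and $f(k)_{\xi'}$ have disjoint ranges and all their
values exceed $\delta$.
\endroster
The {\it outcome} of $L$ from a stem $t$ at $k$ is $(t^k,o(k))$, where
$t^k_i=t_i\cat f(k)_{e(i)}$.

If $K\in X$ assigns a plan to each $k\in J$, the {\it sum} $L\oplus K$
has as indices the pairs $(k,k')$ with $k'$ an index of $K(k)$. Its
ultrafilter is the $U$-sum of the ultrafilters. Its array at $(k,k')$ is
the concatenation of the two arrays, and its obligation is that of
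$k'$. It satisfies (P). We identify plans that differ by a renaming of
indices in $X$. A {\it mixture} is a sum over a plan whose arrays and
obligations are empty. The {\it padding} of $L$ replaces $U$ by the
$U$-sum of copies of a fixed fine $\k$-complete ultrafilter on
$\Cal P_\k(\chi)$ from $X$, and the new coordinate affects neither arrays
nor obligations. The plan $L|b$ is obtained by emptying the arrays outside
$b\times\Theta$ and replacing $o(k)$ by $o(k)|b$.

A {\it frame} is a pair $(\vec m,i)$, where
$\vec m=\langle m_\beta:\beta<\k\rangle$ enumerates a set $a$ without
repetitions and $i$ is higher than all of $a$. For a stem $s$, let
$E(s)$ be the set of limit $\a<\k$ such that $s_m\res\a$ is a function
from $\a$ to $\a$ for each $m\in\{i\}\cup\{m_\beta:\beta<\a\}$. Given
$c\subseteq\k$ and $\a\in E(s)$, put
$$z_\a(s)=(c\cap\a,\ \langle s_{m_\beta}\res\a:\beta<\a\rangle,\ s_i\res\a).$$

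The main definition is by recursion on $\rho(b)$. For $b\subseteq I_h$ it
uses only the $\eta_{h'}$ with $h'<h$.
\roster
\item"(a)" $L$ {\it keeps} a promise $(a,t,Z)$ if $L$ is $a$-good and
$(t,L)\Vdash_aZ$. It {\it keeps $o$ on $b$} if it keeps all promises in
$o|b$.
\item"(b)" $L$ is {\it correct} at a frame $(\vec m,i)$ if the following
holds. Let $c\subseteq\k$, let $g(\vec m,c)=(t_0,\vec Z)$ as in (e), and
let $t=_a^*t_0$. Let $K\in X$, where each $K(k)$ is $a$-good, keeps
$o(k)$ on $a$, and keeps the $a$-promises in $o(k)$. Then for almost all
$(k,k')$ and every $\a\in E(t^k)\setminus E(t)$, the outcome of
$L\oplus K$ from $t$ at $(k,k')$ lies in $Z_\a$ iff $F(z_\a(t^k))=1$. We
call $L$ {\it $b$-correct} if it is correct at all frames contained in
$b$.
\item"(c)" An obligation $o$ is {\it $b$-viable} if it is $a$-viable for
all $a\prec b$ and some $b$-correct plan with constant obligation $o$
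keeps $o$ on $b$. A plan is {\it $b$-good} if it is $b$-correct and all
its obligations are $b$-viable. A {\it $b$-extension} of a $b$-good $L$
is a sum $L\oplus K$ in which each $K(k)$ is $b$-good and keeps $o(k)$ on
$b$.
\item"(d)" Let $b=a$ have size $\le\k$. For an $a$-good $L$ and an
$a$-set $Z$, write $(t,L)\Vdash_aZ$ if, for $L$ and for each of its
$a$-extensions, almost all outcomes from $t$ lie in $Z$. We call $Z$
{\it $a$-convergent} if for every $t$, every $a$-good plan has an
$a$-extension that forces $Z$ or its complement from $t$.
\item"(e)" Let $\vec m$ enumerate $a$. A {\it task} is a pair
$(t_0,\langle Z_\a:\a<\k\rangle)$, where $t_0$ is a stem restricted to
$a$ and the $Z_\a$ are $a$-convergent. Two tasks $(t_0,\vec Z)$ and
$(t_0,\vec Z')$ are {\it equivalent} if $(t,L)\Vdash_aZ_\a\triangle Z'_\a$
never holds with $t=_a^*t_0$. Choose a list
$\langle g(\vec m,c):c\subseteq\k\rangle$ of tasks which, if this is
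possible, contains an equivalent of every task.
\endroster
The group $\Gamma$ acts on arrays through $(i,\eta)\mapsto(\pi i,\eta)$,
and this action commutes with $e$. We choose the list in (e) for one
$\vec m$ in each orbit and transport it to the others. By induction, all
these notions are then $\Gamma$-invariant.

It remains to choose $\eta_h$. A {\it source} is a triple
$(\Bbb B,\langle\dot x_\xi:\xi\in I'\rangle,o)\in X$, where $\Bbb B$ is
admissible, $|\Bbb B|\le\Theta$, and $o$ is an obligation. It must be
forced that $x_\xi\in\k^{\le\k}$ and that no two $x_\xi$ of length $\k$
agree on a final segment. Assign distinct tags $\nu<\chi$ to the sources.

Consider a source with tag $\nu$. Up to equivalence there are $\Theta$
names for families of at most $\chi$ pairs $(c,\vec y)$ with
$c\subseteq\k$, $\vec y\in(\k^\k)^\k$. List them in $X$ as
$\langle\dot D_\zeta:\zeta<\Theta\rangle$. Let $\dot H$ name the set of
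$(c,\vec y,y)$ such that $y$ agrees on a final segment with some
$x_{(i,\eta)}$ and $(c,\vec y)\in D_{\eta(\nu)}$. Fix in $X$ an ordinal
$\theta$ with $V_\theta\prec_{\Sigma_2}V$ and $\Bbb B,\Theta\in V_\theta$,
and a name for an ultrafilter as in Lemma 1. We call its embedding $j$
the embedding of the source. None of this depends on $e$.

Suppose that $e\res I_h$ is known. Take in $V$ an enumeration $\vec m$ of
some $a\subseteq I_h$, a set $c$ with $g(\vec m,c)=(t_0,\vec Z)$, a stem
$t=_a^*t_0$, and $\delta\in\k^I$. In $V[G]$ let $s_m$ be $t_m$ followed by
$x_{e(m)}$ with its first $\delta_m$ entries removed. Suppose that every
$y_\beta=s_{m_\beta}$ has length $\k$. Define $\hat s$ on $j(a)$ to be
$y_\beta$ at $j(m_\beta)$ and $j(t_0)$ elsewhere. Put $(c,\vec y)$ into a
set $D$ if
$$(j(a),\hat s,j(\vec Z)_\k)\in j(o).\tag1$$
There are at most $\mu$ choices of $(\vec m,c,t,\delta)$, so some
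$\dot D_\zeta$ names $D$. Choose $\eta_h$ so that $\eta_h(\nu)$ is such a
$\zeta$, for all sources at once. This completes the recursion.

\proclaim{Lemma 2}
In this situation let $i$ have height $h$, and let $s_i$, defined in the
same way, have length $\k$. Then $j(F)(c,\vec y,s_i)=1$ iff {\rm(1)}
holds.
\endproclaim

\demo{Proof}
For all large $\beta<\k$ we have $\delta_i+\beta=\beta=\lh(t_i)+\beta$. So
$s_i$ agrees with $x_{e(i)}$ on a final segment, and the value is $1$ iff
$(c,\vec y)\in D$. Likewise $y_\beta$ determines $e(m_\beta)$. Hence
$(c,\vec y)$ determines $\vec m$, the task and $\hat s$, and so it is in
$D$ iff (1) holds.
\qed
\enddemo

\proclaim{Lemma 3}
\roster
\item"(i)" For any plan, frame, stem $t$ and $\delta<\k$, for almost all
$k$, every element of $E(t^k)\setminus E(t)$ exceeds $\delta$.
\item"(ii)" The notions for $b$ depend only on $L|b$ and $o|b$. If
$b\subseteq b'$, then $b'$-good plans are $b$-good and $b'$-extensions
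are $b$-extensions.
\item"(iii)" Mixtures, paddings and $b$-extensions of $b$-good plans are
$b$-good, and $b$-extension is transitive. The relation
$(t,L)\Vdash_aZ$ passes to the padding and to the $a$-extensions of $L$.
\item"(iv)" If $L\oplus K$ is an $a$-extension and
$(t^k,K(k))\Vdash_aZ$ for almost all $k$, then $(t,L\oplus K)\Vdash_aZ$.
\item"(v)" If $L$ is $b$-good, then $L|b$ is $I$-good. If $o$ is
$b$-viable, then $o|b$ is $I$-viable.
\endroster
\endproclaim

\demo{Proof}
For an $\a\le\delta$ to enter $E$, one of fewer than $\k$ fixed
coordinates must receive a new value below $\delta$. So (P) gives (i).

The rest is proved by induction on $\rho(b)$. Part (ii) is immediate. For
(iv), an extension of $L\oplus K$ is a sum over $L$ of extensions of the
$K(k)$.

To see that an extension $L\oplus K$ is correct at a frame, let $K'$ be
as in (b). For the points of $E(t^k)\setminus E(t)$, apply the correctness
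of $L$ to $k\mapsto K(k)\oplus K'(k,\cdot)$. By induction these plans are
$a$-good and keep the required promises. For the remaining points, apply
the correctness of $K(k)$ from $t^k$. A plan with empty arrays and
obligations is $I$-good, so mixtures are extensions. A sum over the
padding of $L$ is a sum over $L$ of mixtures. This gives (iii).

For (v), take a frame not contained in $b$. The plan $L|b$ does not
lengthen one of its coordinates, so the sets $E(t^k)$ have a common bound
below $\k$. By (i) there are almost never new points, and correctness is
trivial. Applying this to a witness for the viability of $o$ shows that
$o|b$ is viable everywhere.
\qed
\enddemo

We now take limits of plans. A {\it $b$-tower} is a system in $X$
consisting of a rooted tree of height $\lambda<\k$, an obligation $o(k)$
at each node (empty at the root), and plans $L_{k,\eps}$ for each node
$k$ and each higher level $\eps$. The indices of $L_{k,\eps}$ are the
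nodes of level $\eps$ above $k$, with their obligations. We require that
$L_{k,\eps}$ is $b$-good, keeps $o(k)$ on $b$, is a padding when $\eps$
is the level just above $k$, and that
$$L_{k,\eps'}=L_{k,\eps}\oplus(k'\mapsto L_{k',\eps'})\qquad(\eps<\eps').$$
We write $L_\eps$ for the plans that start at the root. Any $b$-extension
of the last plan of a tower gives, after padding, one more level.

The {\it type} of a tower is the set of promises $(a,t,Z)$, with
$a\prec b$ and $Z$ $a$-convergent, that are kept by some $L_\eps$. The
type of a single plan is defined in the same way. An obligation is
{\it $b$-total} if for all such $a,t,Z$ it contains the promise for $Z$ or
the promise for its complement.

\proclaim{Lemma 4}
Consider a $b$-tower of limit height $\lambda$. Let $o$ be $b$-total, and
either $b$-viable or equal to the type of the tower. Then $o$ is
$b$-viable, and the tower can be extended by a level all of whose nodes
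carry $o$.
\endproclaim

\demo{Proof}
We use a tree forcing in the manner of [Gi86]. A condition is $(k,S)$,
where $S$ is a set of nodes with least element $k$, and for all $k'\in S$
and all higher $\eps$, almost all indices of $L_{k',\eps}$ are in $S$. We
extend a condition by shrinking $S$, and directly if $k$ is unchanged.
Direct extension is $\k$-closed.

Say that $k$ {\it accepts} a statement if some $(k,S)$ forces it. Suppose
that the nodes $k'$ in a measure one set $Y$ for $L_{k,\eps}$ accept it,
with witnesses $S_{k'}$. Let $S$ consist of these $S_{k'}$ and of the
nodes $k''\ge k$ below level $\eps$ for which $Y$ has measure one in
$L_{k'',\eps}$. Then $(k,S)$ is a condition, and each of its extensions is
compatible with some $(k',S_{k'})$. So $k$ accepts the statement. If $k$
accepted neither a statement nor its negation, the nodes above $k$ with
the same property would therefore form a condition with no deciding
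extension. Hence the completion $\Bbb B$ is $\k$-Prikry.

There are at most $\chi$ nodes, so $\Bbb B$ is $\chi^+$-c.c\. and has size
$\le\Theta$. Because of the padding, the generic branch
$\langle k_\eps:\eps<\lambda\rangle$ covers $\chi$ by $\lambda$ sets of
size $<\k$. Under GCH, $\Theta=\chi^+$ thus becomes $\k^+$, and $\Bbb B$
forces GCH. So $\Bbb B$ is admissible in both cases.

Let $\langle x_\xi\rangle$ be the union of the arrays along the generic
branch. By (P) we can shrink any condition so that two given coordinates
receive disjoint sets of values after its stem. So
$(\Bbb B,\langle\dot x_\xi\rangle,o)$ is a source. Let $j$ be its
embedding. Then $k^*=\langle j(k_\eps):\eps<\lambda\rangle\in N$ is a
cofinal branch of the image of the tree.

The new level consists of the cofinal branches in $V$. Let $L_{k,\lambda}$
have as arrays the unions of the arrays along the branches through $k$,
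the constant obligation $o$, and the ultrafilter
$$\{Y: k\text{ accepts }k^*\in j(Y)\}.$$
This is $\k$-complete, and the second paragraph gives
$L_{k,\lambda}=L_{k,\eps}\oplus(k'\mapsto L_{k',\lambda})$. Property (P)
holds since $\lambda<\k$. The whole system is in $X$.

Let $b'\prec b$ or $b'=b$. We show by induction on $\rho(b')$ that each
$L_{k,\lambda}$ is $b'$-good and keeps $o(k)$ on $b'$. For $a\prec b'$ the
induction hypothesis makes $L_{k,\lambda}$ an $a$-extension of each
$L_{k,\eps}$. So it keeps $o(k)$ on $b'$, and $L_\lambda$ keeps the type of
the tower on $b'$. It remains to prove correctness at a frame in $b'$. If
$o$ is the type, $L_\lambda$ will then witness its viability.

Let $c,t,K$ be as in (b). The points that enter $E$ by a level
$\eps<\lambda$ are handled by the correctness of $L_{k,\eps}$, applied to
$k'\mapsto L_{k',\lambda}\oplus K$. There are fewer than $\k$ levels. For
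any other new point $\a$ of an outcome $s$, it suffices to show that
$$F(z_\a(s))=1\quad\text{iff}\quad(a,s,Z_\a)\in o,$$
since $o$ is total and $K$ keeps its $a$-promises. We check this for $k^*$
in $N$, whenever the generic branch passes through $k$.

The outcome of $k^*$ is $s_m=\bigcup_\eps t^{k_\eps}_m$ at $j(m)$, and it is
$j(t)$ outside $j''I$. So only $\a\le\k$ matter. If $\a<\k$, then by (P) and
density the relevant coordinates receive only values above $\a$ from some
level on. So $\a$ does not enter $E$ at the limit. If $\k$ is in $E$, then
$s_m$ has length $\k$ for all $m\in a\cup\{i\}$, and Lemma 2 gives the
equivalence.
\qed
\enddemo

An $a$-good plan is {\it $a$-decisive} if from every stem it forces each
$a$-convergent set or its complement. By Lemma 3, an $a$-extension
$L\oplus K$ is $a$-decisive if $L$ is, or if almost all $K(k)$ are.

Every $b$-good plan has a $b$-extension, because a choice of witnesses for
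the at most $\mu$ viable obligations belongs to $X$. So, after padding, it
begins a tower of height $\omega$. Lemma 4 now yields two facts.
\roster
\item"(A)" If $o$ is $b$-total and $b$-viable, every $b$-good plan has a
$b$-extension with constant obligation $o$.
\item"(B)" If $Q$ is $b$-good and $a$-decisive for all $a\prec b$, its type
is $b$-total and $b$-viable. So every $b$-good plan has a $b$-extension
$L$ such that $L\oplus Q$ is a $b$-extension of $L$.
\endroster

\proclaim{Lemma 5}
For every $b$ there is a $b$-total, $b$-viable obligation, and every
$b$-good plan has a $b$-extension which is $a$-decisive for all
$a\subseteq b$.
\endproclaim

\demo{Proof}
We use induction on $\rho=\rho(b)$. The first assertion is trivial for
$b=\emptyset$. Otherwise each $a\prec b$ is contained in $b_h=b\cap I_h$ for
some $h<\rho$. By Lemma 4 we need only a $b$-tower of limit height whose
type is $b$-total. By induction and Lemma 3(v) there are $I$-good plans
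$Q_h$, $h<\rho$, which are $a$-decisive for all $a\subseteq b_h$.

If $\rho=h+1$, start a tower with $Q_h$. If $\rho$ has cofinality
$\ge\k$, start with a mixture of the $Q_h$ by an ultrafilter containing the
final segments of $\rho$. In the remaining case let $\langle h_\eps\rangle$
be continuous and cofinal in $\rho$, of length $<\k$. We build a tower
whose plans up to level $\eps$ are restricted to $b_{h_\eps}$, and hence are
$I$-good. At successor levels we use the second assertion for
$b_{h_\eps}$. At limit levels we use the first assertion for $b_{h_\eps}$
and Lemma 4. This proves the first assertion. Let $o$ be the obligation
obtained and $T$ a witness for its viability.

Suppose we are given at most $\mu$ properties of $b$-good plans. Suppose
that each passes to extensions, to paddings, and from almost all
components to a mixture, and that each can be achieved by extending any
plan. Then one plan has them all. Indeed, a tower achieves any set of
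fewer than $\k$ of them, and we mix the results by a fine ultrafilter on
$\Cal P_\k(\mu)$.

Fix $a\subseteq b$. Since $o$ is also $a$-total and $a$-viable, this
observation applies to $a$-good plans and gives an $a$-decisive plan $v$.
By (A) we may assume that $v$ has constant obligation $o$. Then
$(v|a)\oplus T$ is $b$-good, $a$-decisive, and $a'$-decisive for all
$a'\prec b$. By (B), every $b$-good plan has an $a$-decisive
$b$-extension. Applying the observation again, we get one $b$-good plan
which is $a$-decisive for all $a\subseteq b$. Now use (B) once more.
\qed
\enddemo

Call a plan {\it decisive} if it is $I$-good and $a$-decisive for all $a$.
For each $I$-viable $o$ fix a decisive plan $W(o)$ that keeps $o$. The
function $W$ is in $X$. Fix also one decisive plan $w$.

By Lemma 5 an $a$-convergent set is $a'$-convergent for all
$a'\supseteq a$. We call it {\it convergent, with support $a$}. The
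convergent sets are closed under complements and intersections of size
$<\k$. For a decisive $v$, the map
$$Z\mapsto Z^v=\{t:(t,v)\Vdash_aZ\}$$
preserves these operations. If $L\oplus K$ is an $I$-extension and all
$K(k)$ are decisive, then
$$t\in Z^{L\oplus K}\quad\text{iff}\quad t^k\in Z^{K(k)}
\text{ for almost all }k.\tag2$$
Call $Z$ {\it null} if $Z^v=\emptyset$. By (B) and (2) this does not
depend on the decisive plan $v$. Let $B$ be the Boolean algebra of
convergent sets modulo null sets.

Any $a$-set that ignores obligations and is closed under appending small
stems is convergent: either some extension enters it almost surely, or its
complement is forced. Two examples are $[t]_a=\{s:s=^*_at\}$ and the set
$\langle t\rangle_a$ of stems which on $a$ have the form $t\cat p$ with $p$
small.

\proclaim{Claim 6}
Let $\Cal Z$ be a family of $a$-convergent sets. Then
$$Y=\{(t,o): o\text{ is $a$-viable and }t\in Z^{W(o|a)}
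\text{ for some }Z\in\Cal Z\}$$
is $a$-convergent and is the supremum of $\Cal Z$ in $B$. If a non-null $Z'$
is below the suprema of fewer than $\k$ such families, we can choose a
member of each so that their intersection with $Z'$ is non-null.
\endproclaim

\demo{Proof}
If $(t,L)\Vdash_aZ$ with $Z\in\Cal Z$, then $(t,L)\Vdash_aY$. For otherwise
$L$ or an extension of it, followed by $k\mapsto W(o(k)|a)$, would force the
complement of $Z$. So $Y$ is an upper bound.

Now take any $(t,L)$. If $L$ or an extension of it has almost all outcomes
in $Y$, then following it by the same plans forces $Y$, by what we just
proved and Lemma 3(iv). Otherwise $(t,L)$ forces the complement of $Y$. So
$Y$ is convergent.

Let $v=(w|a)\oplus K$, where $K(k)=W(o(k)|a)$, and take $t\in(Z')^v$. For
each of the given suprema $Y$ we have $t\in Y^v$. Since $w|a$ is
$a$-decisive, $(t,w|a)\Vdash_aY$. So for almost all $k$, each family has a
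member $Z$ with $t^k\in Z^{K(k)}$, and by (2) also $t^k\in(Z')^{K(k)}$. One
such $k$ proves the last assertion. The case of one family shows that $Y$
is the least upper bound.
\qed
\enddemo

The notion of a $d$-set also makes sense for $d\subseteq I'$ of size
$\le\k$. Call such a set convergent, or null, if its copy under a
height-preserving injection $d\to I$ is. By $\Gamma$-invariance the
injection does not matter. This defines an algebra $B'$, and Claim 6
transfers to it. Let $(I^*,B^*)$ be either $(I,B)$ or $(I',B')$.

Consider the height-preserving injections $\sigma$ from subsets of $I^*$ of
size $\le\k$ into $I$. Fix in $X$ a $\k$-complete ultrafilter on them such
that each such subset is contained in almost all domains. For
$u\in(\k^{<\k})^{I^*}$ and $q\in B^*$, put
$$u\in q^*\quad\text{iff}\quad\sigma u\in(\sigma q)^w
\text{ for almost all }\sigma .$$
Let $\tau$ be a height-preserving injection from any subset of $I$ into
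$I^*$. Choose $\pi_\sigma\in\Gamma$ extending $\sigma\circ\tau$, and let
$w_\tau$ be the mixture of the plans $\pi^{-1}w$ by the induced ultrafilter
on $\Gamma$. That ultrafilter is in $V_{\k^++\omega}$, so $w_\tau$ is a
decisive plan. For $Z$ with support in the domain of $\tau$ we have
$$u\in(\tau Z)^*\quad\text{iff}\quad u\circ\tau\in Z^{w_\tau}.\tag3$$
Thus $q\mapsto q^*$ preserves complements and intersections of size $<\k$,
and $q^*=\emptyset$ iff $q$ is null. Membership of $u$ in $q^*$ depends only
on the restriction of $u$ to a support of $q$. By the $\Delta$-system lemma,
$B^*$ is therefore $(2^\k)^+$-c.c. Both $B^*$ and $q\mapsto q^*$ are in $X$,
since the map $Z\mapsto Z^w$ is in $V_{\k^++\omega}$.

In the next claim the stems on new coordinates play the role of the Cohen
part of an extender based forcing (cf.[Gi10]).

\proclaim{Claim 7}
Let $\Cal D_\nu$, $\nu<\k$, be dense open in $B^*$, and let $u_0$ be a stem on
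a set $d_0\subseteq I^*$ of size $\le\k$. Then $u_0$ extends to a stem $u$ on
a set $d$ of size $\k$ such that the members of each $\Cal D_\nu$ with support
$d$ are predense below $[u]_d$. Consequently $B^*$ adds no sequences of length
$<\k$, and its completion is $\k$-Prikry.
\endproclaim

\demo{Proof}
We enlarge the domain in $\k$ steps. By bookkeeping we consider each pair
consisting of some $\nu$ and a modification of the current stem at fewer
than $\k$ coordinates. If the modified stem has a total extension in $q^*$
for some $q\in\Cal D_\nu$, we add a support of such a $q$ to the domain, and
copy that extension on the new coordinates.

Let $q\in\Cal D_\nu$ be below $[u]_d$, and take $s\in q^*$. Then $s\res d$ is
a modification of $u$ that was considered together with $\nu$, and $s$ shows
that a condition $q'\in\Cal D_\nu$ was found at that step. Now $q'$ has
support $d$ and $s\in(q\cap q')^*$. This proves predensity.

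If $u_0\in q_0^*$ and $d_0$ supports $q_0$, then $q_0\cap[u]_d$ is non-null.
So Claim 6 gives distributivity. It also shows that any $\k$ elements of the
completion agree, below a suitable $[u]_d$, with convergent sets with support
$d$.

For the Prikry property let $P$ consist of the tuples $(\sigma,u,\Cal T,q)$
of the following kind. The map $\sigma:d\to I$ is an injection as above, $u$
is a stem on $d$, $\Cal T$ is an $I$-tower with a last plan $L$, and $q$ is
convergent with support $d$ and $(\sigma u,L)\Vdash_{\sigma d}\sigma q$. The
value of the tuple is $q$. A stronger tuple extends $\sigma$, $u$ and $\Cal T$
and shrinks $q$. Lemma 4 provides lower bounds. To decide an element of the
completion, enlarge $d$, $u$ and $\sigma$ so that it agrees below $[u]_d$ with
a convergent $Z$ with support $d$. Then add a decisive level to $\Cal T$, and
intersect $q\cap[u]_d$ with $Z$ or its complement, whichever is forced.
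\qed
\enddemo

A generic $G\subseteq B^*$ determines sequences
$x_\xi=\bigcup\{p:\{s:p\subseteq s_\xi\}\in G\}$. They are functions
$\k\to\k$, and no two agree on a final segment. To see this, take
$i\ne i'$ in $I$. On a dense family of functions $y:I'\to\k$, take an
ultrafilter making the values $y(\xi)$ pairwise distinct and arbitrarily
large. For $\beta<\k$, let the array at $y$ repeat $y(\xi)$ exactly $\beta$
times for $\xi\in\{i,i'\}\times\Theta$, and let the obligation be empty. This
plan is $I$-good by Lemma 3(i). Mix these plans over unboundedly large
$\beta$ and append $w$. By (2), every non-null $Z$ has some $s\in Z^w$ such
that $s_i$ and $s_{i'}$ differ at a position as large as we please. The
assertion follows by density.

\proclaim{Claim 8}
$B^*$ forces that $\Phi_\k$ fails.
\endproclaim

\demo{Proof}
First, the lists in (e) do contain an equivalent of every task. Suppose
$(t,L)\Vdash_aZ_\a\triangle Z'_\a$ with $t=_a^*t_0$. Extending $L|a$ to a
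decisive plan shows that $(Z_\a\triangle Z'_\a)\cap[t_0]_a$ is non-null. So
tasks with the same $t_0$ and the same sets $Z_\a^w\cap[t_0]_a$ are
equivalent. The stems in $[t_0]_a$ have only $\k$ restrictions to $a$, so
there are $2^\k$ possibilities.

Fix a frame, a listed task $g(\vec m,c)=(t_0,\vec Z)$ and a stem
$t=_a^*t_0$. Put $a^+=a\cup\{i\}$. Let $M_\a$ be the $a^+$-convergent set of
those $(s,o)$ for which $\a\in E(s)$ and $F(z_\a(s))$ is not the truth value
of $(s,o)\in Z_\a$. Let $Y$ be the supremum of $\{M_\a:\a\notin E(t)\}$ given
by Claim 6. We claim that
$$t\notin Y^v\quad\text{for every decisive }v.\tag4$$
Otherwise, for almost all $k$ there is $\a\notin E(t)$ such that
$K(k)=W(o(k)|a^+)$ forces $M_\a$ from $t^k$. By Lemma 3(i), $\a\in E(t^k)$.
This contradicts the correctness of $v$.

Now let a condition $q$ and a name $\dot g$ for a function $\k\to2$ be
given. We apply Claim 7 and identify the support, together with one higher
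coordinate, with a subset of $I$. So we may assume that $q\subseteq[t_0]_a$,
and that below $q$ we have $\dot g(\a)=1$ iff $Z_\a\in G$, for a listed task.
Take $t\in q^w$. By (4), $q\setminus Y$ is non-null. It forces that
$F(z_\a(x))=\dot g(\a)$ for all $\a\in E(x)\setminus E(t)$, and this set
contains a club.

Code $(c,\langle x_{m_\beta}:\beta<\k\rangle,x_i)$ as an element of $2^\k$ by
G\"odel pairing. The coding commutes with restriction on a club, so it turns
$F$ into a coloring that codes every $g$.
\qed
\enddemo

It remains to prove the reflection properties of $\k$. For this we show that
forcing with $B'$ itself gives rise to good plans.

Let $C$ be trivial in case (1) and $Col(\k,\chi)$ in case (2). Let $\Bbb A$ be
the completion of $B'\times C$. The poset $C$ is still $\k$-closed after $B'$.
So $\Bbb A$ is $\k$-Prikry, as witnessed by pairs $(p,\dot r)$ with $\dot r$ a
$B'$-name: first strengthen $\dot r$ to decide the statement, then strengthen
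$p$ to decide which way. The algebra $\Bbb A$ is $\chi^+$-c.c\. of size
$\le\Theta$. In case (2) it collapses $\chi$ to $\k$, and so it forces GCH.

Let $o^*$ be the type of the decisive plan $w_e$ from (3). Then
$(\Bbb A,\langle\dot x_\xi\rangle,o^*)$ is a source. Let $j$ be its embedding
and $\theta$ its ordinal.

Let $J\in X$ be the set of triples $k=(n,\a,y)$, where $n\in[I]^{<\k}$,
$\a<\k$, and $y$ belongs to a fixed dense family of functions
$I'\to\k^\a$. By density in $N$, there is $k^*=(j''I,\k,y)\in j(J)$ with
$y(j(\xi))=x_\xi$ for all $\xi\in I'$. Fix a name for $k^*$ in $X$. For a stem
$t$, let $t*k$ be $y(e(i))$ at $i\in n$ and $t_i$ elsewhere.

For $u\in X\cap(\k^{<\k})^{I'}$ and $r\in C$ we define a plan $R_{u,r}$ on $J$
with constant obligation $o^*$. Its array at $k$ has, at $\xi\in n\times\Theta$,
the sequence $y(\xi)$ with its first $\lh(u_\xi)$ entries removed, filled up
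with zeros to length $\a$. Its ultrafilter extends the $\k$-complete filter
$$\{Y\subseteq J:(q,r)\Vdash k^*\in j(Y)\text{ for some $q$ with }u\in q^*\}.$$
We choose these ultrafilters by a function of $(u,r)$ that belongs to $X$.

To check (P), let $q$ be the set of stems that extend $u$ at $\xi$ and $\xi'$
by disjoint sets of values above $\delta$. It is the difference of two sets
closed under appending, so it is convergent. By (3) and (P), $u\in q^*$. And
$q$ forces the required property of $k^*$.

\proclaim{Lemma 9}
Suppose that all $R_{u,r}$ are $a$-good and keep $o^*$ on $a$. Let $K\in X$
assign to each $k\in J$ an $a$-good plan that keeps $o^*$ on $a$, or let every
$K(k)$ be the one-point plan with empty array and obligation $o^*$. Let $Z$ be
$a$-convergent, let $t$ be a stem, and put
$$Y=\{k:\text{almost all outcomes of $K(k)$ from $t*k$ lie in }Z\}.$$
Then $e([t]_a)$ forces that $eZ\in G$ iff $k^*\in j(Y)$.
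\endproclaim

\demo{Proof}
Passing to complements, it suffices to refute that some $(q,r)$ with
$q\subseteq e(Z\cap[t]_a)$ forces $k^*\notin j(Y)$. Write $q=\tau Z'$, where
$\tau$ extends $e\res a$ and its domain $a'$ supports $Z'$.

By (A) there is an $a$-decisive $I$-good plan $v=v|a$ with constant obligation
$o^*|a$. By (3), $w_\tau$ and $w_e$ agree on sets with support in $a$, so
$w_\tau$ keeps $o^*|a$. Hence $v\oplus w_\tau$ is decisive, and we can pick
$s\in(Z')^{v\oplus w_\tau}$. Then $s=_a^*t$. Also $(s,v)\Vdash_aZ$, because $v$
is $a$-decisive and $Z'\subseteq Z$. By (2), $s^l\in(Z')^{w_\tau}$ for almost
all indices $l$ of $v$.

From a dense family in $X$ choose $(y_0,y_1):I'\to\k^{<\k}\times2$ such that
for $i\in a'$ we have $y_0(\tau i)=s_i$, and $y_1(\tau i)=1$ iff $i\in a$. With
$f$ the array function of $v$, put
$$u(l)_\xi=\cases y_0(\xi)\cat f(l)_\xi&\text{if }y_1(\xi)=1,\\
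y_0(\xi)&\text{otherwise.}\endcases$$
The function $l\mapsto u(l)$ is in $X$, although $\tau$ need not be. Since
$u(l)\circ\tau=s^l\res a'$, (3) gives $u(l)\in q^*$ for almost all $l$.

Fix such an $l$. Almost all indices $k$ of $R_{u(l),r}$ are outside $Y$.
Moreover, for almost all $k$ the outcome of $R_{u(l),r}$ from $s^l$ agrees with
$t*k$ on $a$. Indeed, $\langle u(l)\rangle_{e''a}$ forces that for $k^*$ both
stems are $x_{e(i)}$ at $j(i)$, $i\in a$, and $j(t)$ on the rest of $j(a)$.

Therefore $v\oplus(l\mapsto R_{u(l),r}\oplus K)$ is an $a$-extension of $v$, and
almost all of its outcomes from $s$ lie outside $Z$. This contradicts
$(s,v)\Vdash_aZ$.
\qed
\enddemo

\proclaim{Claim 10}
For every $a$, all $R_{u,r}$ are $a$-good and keep $o^*$ on $a$.
\endproclaim

\demo{Proof}
The obligation $o^*$ is viable by (B). By induction on rank, it suffices to
assume the claim for $a$ and prove two things: $R_{u,r}$ keeps the $a$-promises
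in $o^*$, and it is correct at the frames $(\vec m,i)$ in which $\vec m$
enumerates $a$.

Fix a stem $t$, let $t^k$ denote the outcomes of $R_{u,r}$, and put
$\bar u=u\circ e$. For an $a$-convergent $Z$ define its translate, on the
coordinates in $a$, by
$$\tilde Z=\{(\bar u\cat p,o):p\text{ is small and }(t\cat p,o)\in Z\}.$$
It is $a$-convergent. For either no extension of a given plan enters
$\langle\bar u\rangle_a$ almost surely, or we can enter it and then append
decisive plans. Clearly $\bar u\in\tilde Z^v$ iff $t\in Z^v$. By Lemma 9 for
$\bar u$ and $\tilde Z$, the condition $\langle u\rangle_{e''a}$ forces
$$e\tilde Z\in G\quad\text{iff}\quad
k^*\in j(\{k:\text{almost all outcomes of $K(k)$ from $t^k$ lie in }Z\}).\tag5$$

If $(a,t,Z)\in o^*$, then $u\in(e\tilde Z)^*$ by (3). So by (5), almost all
outcomes from $t$ of $R_{u,r}$ and of each of its $a$-extensions lie in $Z$.
Thus the promise is kept.

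Now let $c,t,K$ be as in (b), and let $M_\a$ and $Y$ be as in Claim 8. Translate
these sets on $a^+$. The construction in Claim 6 commutes with translation, so
$\tilde Y$ is the supremum of the $\tilde M_\a$, $\a\notin E(t)$. Put
$$q=\langle u\rangle_{e''a^+}\setminus e\tilde Y .$$
By (4) for $w_e$ and by (3), $u\in q^*$. So it suffices to show that $q$ forces
the conclusion of (b) for $k^*$ in $N$.

Only $\a\le\k$ can belong to $E$ of the outcome of $k^*$. For $\a<\k$ outside
$E(t)$ we have $e\tilde M_\a\notin G$. By (5) for $Z_\a$, this is the required
equivalence. For $\a=\k$ the equivalence follows from Lemma 2 with
$\delta_m=\lh(\bar u_m)$, since $o^*$ is total and $K$ keeps its $a$-promises.
\qed
\enddemo

\proclaim{Claim 11}
Let $q\subseteq[t]_a$ be non-null, and let $q$ and $Z_p$, $p\in V_\k$, be
$a$-convergent. Suppose that $\k<\gamma<\theta$ and that $eq$ forces in $\Bbb A$
that $V_\gamma\models\varphi(A,\k)$, where $A=\{p:eZ_p\in G\}$. Then there are
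$\a<\beta<\k$ and $A'\subseteq V_\a$ with $V_\beta\models\varphi(A',\a)$, and a
non-null $q'\subseteq q$ which forces $\{p\in V_\a:Z_p\in G\}=A'$.
\endproclaim

\demo{Proof}
For $k\in J$ put $A_k=\{p:t*k\in Z_p^{w_e}\}$. Let $G$ contain $eq$, and apply
Lemma 9 with $K$ constantly $w_e$. It shows that
$k^*\in j(\{k:t*k\in q^{w_e}\})$, and that $j(\langle A_k\rangle)_{k^*}\cap V_\k=A$.
Also $V_\gamma^N=V_\gamma^{V[G]}$ and $\gamma<j(\k)$. By elementarity there are
$k\in J$ and $\a<\beta<\k$ such that $t*k\in q^{w_e}$ and
$V_\beta\models\varphi(A_k\cap V_\a,\a)$.

For each $p\in V_\a$, intersect $q$ with $Z_p$ if $p\in A_k$ and with its
complement otherwise. The result $q'$ is non-null, since $t*k\in(q')^{w_e}$.
\qed
\enddemo

In case (1) the final model is the extension of $V$ by $B'$. By [Lu22], $\k$ is
strongly unfoldable iff it is shrewd. This means that whenever $A\subseteq V_\k$,
$\gamma>\k$ and $V_\gamma\models\varphi(A,\k)$, there are $\a<\beta<\k$ with
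$V_\beta\models\varphi(A\cap V_\a,\a)$.

Suppose that some condition forces a counterexample. Since
$V_\theta\prec_{\Sigma_2}V$, we may take $\gamma<\theta$. By Claim 7 and a
height-preserving permutation of $I'$, we may assume that the condition and the
name have the form in Claim 11. As $B'$ does not change $V_\k$, the condition
$eq'$ forces that $\varphi$ reflects, a contradiction. With Claim 8 this proves
(1).

In case (2) the final model is the extension of $V$ by $B$. As in Claim 8, there
are only $\k^+$ conditions that lie below sets $[t]_a$ and have support $a$. They
are dense, and by Claim 7 every new subset of $\k$ is determined by $G$ and a
$\k$-sequence of them from $V$. So GCH holds. Also $\k$ remains inaccessible, and
we need only the tree property.

Suppose that $q$ forces that $\{p:Z_p\in G\}$ is a subtree of $2^{<\k}$ of height
$\k$ with no cofinal branch, where $q$ and the $Z_p$ are as in Claim 11. Then $eq$
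forces the same in $B'$. For otherwise, by Claim 7, a branch is described below
some stronger condition by $\k$ convergent sets with a common support. That these
sets describe a branch is expressed by Boolean relations of size $<\k$. An
injection of the support into $I$ that inverts $e$ on $a$ would copy this
description into $B$ below $q$.

The $\k$-closed forcing $C$ adds no branch either, since a descending
$\k$-sequence of conditions deciding one would produce a branch already before
$C$. So $eq$ forces in $\Bbb A$ that the tree has no branch of length $\k$. Apply
Claim 11 with $\gamma=\k+\omega$, letting $\varphi$ also say that there is no
largest ordinal. We get $q'\subseteq q$ and $\a<\k$ such that $q'$ forces that the
tree has no branch of length $\a$. This is absurd, since the tree has a node on
level $\a$. So $\k$ is weakly compact, and Claim 8 completes the proof.
\qed {Theorem}
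\enddemo

\subhead Remark 1 \endsubhead
The coloring codes every function on a club. So in both models the weak diamond
fails on every stationary subset of $\k$, in particular on the regular cardinals,
as asked in [GaS20]. Of course $\diamondsuit_\k$ fails as well. For the
corresponding questions about $\diamondsuit_\k$ see [BZ22] and [GS95, Problem 6].
By [JK69], strong unfoldability in the Theorem cannot be replaced by subtlety.

\subhead Remark 2 \endsubhead
The measures of a Radin sequence are linearly ordered. Once the sequence is long
enough to give weak compactness, the position of a measure in it can be used to
guess subsets of $\k$ (cf.[BZ21]). J.Witzany showed that the Mitchell ordering can
be made far from linear by splitting a generic object into independent pieces
(cf.[Wi93]). That suggested looking for a symmetric family of measures, although
his theorem is not used above.

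\subhead Remark 3 \endsubhead
I do not know whether GCH can be added to part (1). The collapse $C$ adds
$\diamondsuit_\k$, so in case (2) the extension by $\Bbb A$ and the final model
already disagree about a $\Pi^1_2$ statement. The exact consistency strength is
also open. Lower bounds in terms of measures of high Mitchell order follow from
[Ze00].

\Refs
\widestnumber\key{BGH19}
\ref\key BN19 \by O. Ben-Neria
\paper Diamonds, compactness, and measure sequences
\paperinfo arXiv:1705.01611\endref
\ref\key BGH19 \by O. Ben-Neria, S. Garti and Y. Hayut
\paper Weak prediction principles \paperinfo arXiv:1610.08620\endref
\ref\key BZ21 \by O. Ben-Neria and J. Zhang
\paper Compactness and guessing principles in the Radin extensions
\paperinfo arXiv:2105.01037\endref
\ref\key BZ22 \by O. Ben-Neria and J. Zhang
\paper Approximating diamond principles on products at an inaccessible cardinal
\paperinfo arXiv:2209.04784\endref
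\ref\key DS78 \by K. Devlin and S. Shelah
\paper A weak version of $\diamondsuit$ which follows from
$2^{\aleph_0}<2^{\aleph_1}$ \jour Israel J. Math. \vol 29 \yr 1978\endref
\ref\key DH06 \by M. D\v zamonja and J. D. Hamkins
\paper Diamond (on the regulars) can fail at any strongly unfoldable cardinal
\jour Ann. Pure Appl. Logic \vol 144 \yr 2006\endref
\ref\key EK65 \by R. Engelking and M. Kar\l owicz
\paper Some theorems of set theory and their topological consequences
\jour Fund. Math. \vol 57 \yr 1965\endref
\ref\key GaS20 \by S. Garti and S. Shelah \paper Double weakness
\paperinfo arXiv:2002.03573\endref
\ref\key Gi86 \by M. Gitik
\paper Changing cofinalities and the nonstationary ideal
\jour Israel J. Math. \vol 56 \yr 1986\endref
\ref\key Gi10 \by M. Gitik \paper Prikry-type forcings
\inbook Handbook of Set Theory \publ Springer \yr 2010\endref
\ref\key GS89 \by M. Gitik and S. Shelah
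\paper On certain indestructibility of strong cardinals and a question of
Hajnal and Shelah \jour Arch. Math. Logic \vol 28 \yr 1989\endref
\ref\key GS95 \by M. Gitik and S. Shelah \paper Less nonstationary ideals
\paperinfo arXiv:math/9503203\endref
\ref\key Go16 \by M. Golshani
\paper (Weak) diamond can fail at the least inaccessible cardinal
\paperinfo arXiv:1607.00751\endref
\ref\key Ha92 \by K. Hauser \paper Indescribable cardinals without diamonds
\jour Arch. Math. Logic \vol 31 \yr 1992\endref
\ref\key JK69 \by R. Jensen and K. Kunen
\paper Some combinatorial properties of $L$ and $V$
\paperinfo manuscript \yr 1969\endref
\ref\key La78 \by R. Laver
\paper Making the supercompactness of $\k$ indestructible under $\k$-directed
closed forcing \jour Israel J. Math. \vol 29 \yr 1978\endref
\ref\key Lu22 \by P. L\"ucke
\paper Strong unfoldability, shrewdness and combinatorial consequences
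\jour Proc. Amer. Math. Soc. \vol 150 \yr 2022\endref
\ref\key Wi93 \by J. Witzany
\paper Any behaviour of the Mitchell ordering of normal measures is possible
\paperinfo arXiv:math/9312203\endref
\ref\key Ze00 \by M. Zeman \paper $\diamondsuit$ at Mahlo cardinals
\jour J. Symbolic Logic \vol 65 \yr 2000\endref
\endRefs

\enddocument
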